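\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[totalwidth=16.5cm,totalheight=23cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{propx}[thmx]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\tM}{\widetilde M}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Closed manifolds modelled on $\SO(2n,2)/\U(n,1)$]{Completeness of closed manifolds locally modelled on $\SO(2n,2)/\U(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

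\begin{abstract}
Let $\X=\SO_0(2n,2)/\U(n,1)$ with $n\geq3$, a pseudo-Riemannian symmetric space of signature $(2n,n(n-1))$. We prove that every closed manifold locally isometric to $\X$ is a quotient of $\X$, and hence is geodesically complete. No assumption is made on the holonomy or on the developing map.

The main ingredient is a sharp Lipschitz estimate, in the nuclear norm, for the isotropic planes attached to the ideal boundary of the universal cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A manifold locally modelled on a homogeneous space $G/H$ is \emph{complete} if its developing map is a covering of $G/H$. When $H$ is compact, closed manifolds are complete by the Hopf--Rinow theorem. Whether this remains true for the pseudo-Riemannian symmetric spaces of semisimple groups is a long-standing question; see \cite{Th} and, for a recent formulation, \cite{MO}. For a given model, a positive answer turns every theorem on its compact quotients into a theorem on closed locally symmetric manifolds.

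Carri\`ere \cite{Ca} proved that closed flat Lorentzian manifolds are complete, and Klingler \cite{Kl} extended this to constant curvature. In these geometries, the holonomy flattens a small ball onto a lightlike hypersurface, and this forces the universal cover to be convex. When the limit has higher codimension, the convexity argument breaks down. Tholozan \cite{Th} observed that two such limits in the boundary of a divisible domain cannot cross transversally. This principle gives completeness for several models under the \emph{Kleinian} assumption, namely that the manifold is a quotient of an open subset of the model \cite{Th,DGH1,DGH2}. Without that assumption, two limits may cross in the model while lying on different sheets of the universal cover, and no contradiction results.

In this paper we overcome this difficulty for one of the few infinite families of irreducible non-Riemannian symmetric spaces known to have compact quotients.

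\subsection{Main result}
Let $G=\SO_0(2n,2)$ and $H=\U(n,1)$. The space $\X=G/H$ is a connected component of the set of orthogonal complex structures on $\R^{2n,2}$. It is simply connected, and the Killing form gives it a metric of signature $(2n,n(n-1))$. Uniform lattices of $\SO(2n,1)$ act properly and cocompactly on $\X$ \cite{Ko}. So do some fundamental groups of Gromov--Thurston manifolds \cite{MST}, which are not lattices.

\begin{thmx}\label{main}
Let $n\geq3$, and let $M$ be a closed connected pseudo-Riemannian manifold locally isometric to $\X=\SO_0(2n,2)/\U(n,1)$. Then the developing map $\tM\to\X$ is a diffeomorphism. In particular, $M$ is geodesically complete.
\end{thmx}

Kassel and Tholozan \cite{KT} showed that proper cocompact actions on $\X$ are stable under small deformations, so completeness was known for structures close to a complete one. Theorem \ref{main} applies to all structures on all closed manifolds. The limits of balls have codimension $2n-2$ here, so it does not follow from the method of Carri\`ere and Klingler. For $n=1$ the space $\X$ is Riemannian. Our proof does not cover $n=2$.

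\subsection{Strategy of the proof}
The isometry group of $\X$ has finitely many components, and its identity component is $G/\{\pm1\}$. We pass to a finite cover and assume from now on that the holonomy lies in this component.

\subsubsection{Ideal points and their planes}
The space $\X$ is swept out by Euclidean spaces of dimension $2n-2$, which we call \emph{slices}. A connected component of the preimage of a slice in $\tM$ is a flat Riemannian manifold, called a \emph{sheet}. Each ideal point of a sheet determines an isotropic plane of $\R^{2n,2}$. We show that if two ideal points lie on the boundary of a ball embedded in a sheet, then their planes meet (Proposition \ref{key}). This replaces the transversality argument of the Kleinian case.

To prove it, we consider the best Lipschitz constant of the map sending an ideal point to its plane, over all sheets at once. If this constant were greater than $1$, moving the slice would increase it. The use of a best Lipschitz constant is in the spirit of \cite{GK}.

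\subsubsection{Reduction result}
The second step turns this local information into a constraint on the holonomy.

\begin{propx}\label{reduction}
Assume that some sheet has an ideal point. Then at least one of the following holds:
\begin{enumerate}
\item the holonomy preserves an isotropic line;
\item the holonomy preserves an isotropic plane which is invariant under none of the complex structures in the image of the developing map.
\end{enumerate}
\end{propx}

In both cases $M$ carries a line field. This is impossible, because the Euler characteristic of $M$ is a nonzero multiple of its volume. So all sheets are complete, and Theorem \ref{main} follows.

\subsection{Organization of the paper}
Section \ref{sec2} introduces slices, sheets and a way of transporting one sheet into its neighbours. Section \ref{sec3} contains the Lipschitz estimate. Proposition \ref{reduction} is proved in Section \ref{sec4}, and Theorem \ref{main} in Section \ref{sec5}.

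\section{Preliminaries on slices and sheets}\label{sec2}

We write $J_x=\dev(x)$ for $x\in\tM$, and $g\cdot J=gJg^{-1}$. The letter $C$ denotes positive constants which may change from line to line.

\subsection{Slices}
Let $F=\C^{n-1}$ with its real inner product, and write $\R^{2n,2}=\R^2\oplus F\oplus\R^2$, with quadratic form $(u,f,\varphi)\mapsto 2\,u\cdot\varphi+|f|^2$. Denote the first and last summands by $\Pi$ and $\Pi'$. Let $j$ be the rotation of $\R^2$ by a right angle, and take $J_0=\diag(j,i,j)$ as base point of $\X$.

An isotropic vector orthogonal to an isotropic plane belongs to it. We say that two isotropic planes \emph{meet} if they share a line, and are \emph{transverse} otherwise. For a real linear map $A\colon F\to\R^2$ and $c\in\R$, set
\[
n(A,c)(u,f,\varphi)=\bigl(u+Af-(\tfrac12AA^T+cj)\varphi,\ f-A^T\varphi,\ \varphi\bigr).
\]
These maps form a Heisenberg group $N\leq G$, which acts simply transitively on the isotropic planes transverse to $\Pi$. We call $(A,c)$ the \emph{coordinates} of the plane $P=n(A,c)\Pi'$. The space $P^\perp\cap\Pi^\perp$ is the graph of $A$. We also use the elements $a_r=\diag(r,1,r^{-1})$ and the block diagonal subgroup $L=\SL_2(\R)\times\SO(F)$. They act on coordinates by $a_r(A,c)=(rA,r^2c)$ and $(m,k)(A,c)=(mAk^{-1},c)$.

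If $A$ has rows $b_1,b_2\in F$, put
\[
\pi(A)=b_2-ib_1\in F.
\]
Then $n(A,c)$ commutes with $J_0$ if and only if $A$ is complex linear, that is, $\pi(A)=0$. So the closed orbit $\Sigma=N\cdot J_0$ is identified with $F$ by the \emph{position} $w(n(A,c)\cdot J_0)=\pi(A)$. A plane $P$ with coordinates $(A,c)$ is preserved by exactly one element of $\Sigma$, whose position is $w(P):=\pi(A)$.

A \emph{slice} is a $G$-translate of $\Sigma$. Let $\xi_0$ be the first basis vector of $\Pi$. Given $J\in\X$ and an isotropic vector $\xi\neq0$, choose $g\in G$ sending $(J_0,\xi_0)$ to $(J,\xi)$. The slice $\Sigma(J,\xi)=g\Sigma$ and its Euclidean metric do not depend on $g$. Multiplying $\xi$ by $t\in\C^*$ divides distances by $|t|$. Here and below, complex notions at $J$ refer to the complex structure $J$.

\begin{lemma}\label{distance}
Let $P$ be an isotropic plane which is not $J$-invariant. Then $U=P+JP$ has Hermitian signature $(1,1)$. Let $q_P(J,\xi)$ be the norm of the orthogonal projection of $\xi$ to $U^\perp$. For $\xi\neq0$ isotropic, $P$ is transverse to $\C\xi$ if and only if $q_P(J,\xi)\neq0$. In that case, the element of $\Sigma(J,\xi)$ preserving $P$ is at distance $2/q_P(J,\xi)$ from $J$.
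\end{lemma}

\begin{proof}
In a semidefinite complex plane, the isotropic vectors form a complex subspace. Hence $U$ has signature $(1,1)$. In a unitary basis $(e,v)$ of $U$ with $e$ timelike, $P$ is the graph of an antilinear isometry. After changing the phase of $v$, we have $P=\{ze+\bar zv\}$. So $P$ meets every isotropic complex line of $U$, and no other.

If $q=q_P(J,\xi)\neq0$, we may assume that $\xi=qe+\xi'$ with $\xi'\in U^\perp$. Take $F=(\C e+\C\xi')^\perp$. Then $P^\perp\cap(\C\xi)^\perp$ is the graph of the map $A$ which sends $zv$ to $\bar z\xi/q$ and vanishes on $(\C v)^\perp\cap F$. Its rows are $v/q$ and $-iv/q$, so $|\pi(A)|=2/q$.
\end{proof}

\subsection{Sheets and ideal points}
A \emph{frame} at $J$ is an orthogonal involution $\sigma$, commuting with $J$, such that $\langle\cdot,\sigma\cdot\rangle$ is positive definite. An example at $J_0$ is $\sigma_0(u,f,\varphi)=(\varphi,f,u)$. The frames at $J$ form a complex hyperbolic space, which is contractible. We can therefore fix a smooth equivariant choice of a frame $\sigma_x$ at $J_x$, for $x\in\tM$. The pairs $(J,\sigma)$ form a homogeneous space of $G$ with compact stabilizer. We give it an invariant Riemannian metric, and pull this metric back to $\tM$. The result is complete, since $M$ is closed.

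A \emph{sheet} $S$ is a connected component of the preimage of a slice under $\dev$. We put $S$ in \emph{standard position} by composing $\dev$ with an element of $G$ so that this slice is $\Sigma$. Then $w\colon S\to F$ is a local diffeomorphism, well defined up to a similarity. It induces a flat path metric $d$ on $S$. The points added to $S$ in its metric completion $\overline S$ are called \emph{ideal points}.

For $x\in S$, the plane $P(x)=\sigma_x\Pi$ is $J_x$-invariant and transverse to $\Pi$. Let $(A(x),c(x))$ be its coordinates, so that $w(x)=\pi(A(x))$. The form $\langle\cdot,\sigma_x\cdot\rangle$ is $j$-invariant on $\Pi$, hence equal to $r(x)^{-2}$ times the standard one for some $r(x)>0$. The element
\[
h_x=n(A(x),c(x))\,a_{r(x)}
\]
sends $(J_0,\sigma_0)$ to $(J_x,\sigma_x)$.

\begin{lemma}\label{lipschitz}
There is a constant $C$ such that the following hold on every sheet in standard position.
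\begin{enumerate}
\item The metric $|dw|/r$ is complete, and $|dr|+|dA|\leq C|dw|$.
\item The maps $r$ and $P$ extend continuously to $\overline S$, and the ideal points are the zeros of $r$.
\item If $a$ is ideal and $P(a)=\Pi'$, then $|A(x)|\leq Cd(a,x)$ and $|c(x)|\leq Cd(a,x)^2$ for all $x\in\overline S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By cocompactness, the metric of $\tM$ is equivalent to the norm of $dJ_x$ measured with $\sigma_x$. Along $S$, this norm is a constant multiple of $|dw|/r$. As $S$ is closed in $\tM$, the metric $|dw|/r$ is complete, and $|h_x^{-1}dh_x|\leq C|dw|/r$. The components of $h_x^{-1}dh_x$ are $dr/r$, $dA/r$ and $(dc-\omega(A,dA))/r^2$, where $\omega$ is a fixed alternating form. This gives (1), and (2) and (3) follow by integration.
\end{proof}

In particular, the ball of radius $r(x)/C$ about $x$ embeds in $S$. We call $P(a)$ the \emph{plane} of the ideal point $a$.

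An open set $D\subset S$ is \emph{convex} if $w$ maps it injectively onto a convex set. We then identify $D$, and its closure in $\overline S$, with their images in $F$. If two convex sets $D,D'$ intersect, then $w$ is injective on $D\cup D'$, by uniqueness of lifts of segments. Consequently,
\begin{equation}\label{overlap}
\text{no ideal boundary point of $D'$ has its position in $w(D)$.}
\end{equation}

\begin{defi}
Two distinct ideal points $a,b$ of a sheet are \emph{joined} if they lie on the boundary of a bounded convex set containing the open segment $(a,b)$.
\end{defi}

\subsection{Transport}
We move a point $x$ to nearby slices while keeping the plane $P(x)$ invariant.

\begin{lemma}\label{transport}
Let $S$ be a sheet in standard position, and let $S_\Lambda$ be the subset where $r$, $|A|$ and $|c|$ are at most $\Lambda$. For $g$ in a neighbourhood of $1\in G$ which depends on $\Lambda$ but not on $S$, there are maps $T_g\colon S_\Lambda\to\dev^{-1}(g\Sigma)$, jointly continuous in $g$ and $x$, with $T_1=\mathrm{id}$. In the standard position $g^{-1}\circ\dev$ they satisfy:
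\begin{enumerate}
\item $w(T_gx)=w(g^{-1}P(x))$;
\item $r(T_gx)=O(r(x))$, and the coordinates of $P(T_gx)$ and $g^{-1}P(x)$ differ by $O(r(x))$.
\end{enumerate}
For $g\in L$ near $1$, the map $T_g$ is defined on all of $S$, and the neighbourhood and the estimates for $r$ and $A$ do not depend on $\Lambda$.
\end{lemma}

\begin{proof}
By cocompactness, there is a fixed ball about $1$ in $G$ on which $u\mapsto h_xu\cdot J_0$ lifts to a map $u\mapsto x_u\in\tM$ with $x_1=x$. Moreover, $(h_xu)^{-1}\cdot\sigma_{x_u}$ stays in a fixed compact set.

Write $h_x=\nu a_r$ with $\nu\in N$. For $g$ near $1$, decompose $\nu^{-1}g\nu=p\nu'$, where $p$ is near $1$ and fixes $\Pi'$, and $\nu'\in N$. On the Lie algebra of the stabilizer of $\Pi'$, conjugation by $a_r^{-1}$ has eigenvalues $1,r,r^2$. So $u=a_r^{-1}pa_r$ is uniformly close to $1$, and we set $T_gx=x_u$. If $g\in L$, then $u=p=g$ for all $x$.

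We have $g^{-1}h_xu=\tilde\nu a_r$, where $\tilde\nu=g^{-1}\nu p=\nu\nu'^{-1}\in N$ and $\tilde\nu\Pi'=g^{-1}P(x)$. This gives (1). In the new standard position, $h_{T_gx}$ is the product of $\tilde\nu a_r$ with a bounded element $n(A',c')a_{r'}$. This gives (2).
\end{proof}

Let $D\subset S$ be bounded and convex. Then $r$ is bounded and $P$ is Lipschitz on $D$. So $\Phi_g=w\circ T_g\colon D\to F$ differs from the identity by an $\varepsilon$-Lipschitz map, where $\varepsilon=O(|g-1|)$. Hence $T_g$ extends to $\overline D$. By Lemma \ref{transport}(2), \emph{it sends each ideal point to an ideal point with the same plane}, written $g^{-1}P$ in the new standard position.

Extend $\Phi_g-\mathrm{id}$ to an $\varepsilon$-Lipschitz map on $F$, with $\varepsilon<1/2$. Then $\Phi_g$ is a homeomorphism of $F$, and
\[
\bigl|\Phi_g^{-1}(\Phi_g(y)+v)-(y+v)\bigr|\leq2\varepsilon|v|.
\]
We deduce the following.

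\begin{cor}\label{cones}
If $D$ contains a truncated open round cone with vertex $y\in\overline D$, then $T_g(D)$ contains a parallel cone with vertex $T_gy$, whose angle and relative length are smaller by at most $O(\varepsilon)$. In particular, if $a$ and $b$ are joined, then so are $T_ga$ and $T_gb$ for $g$ near $1$.
\end{cor}

\subsection{The radius function}
For $x\in\tM$ and $\xi\neq0$ isotropic, consider the sheet through $x$ over $\Sigma(J_x,\xi)$. Let $\rho(x,\xi)\in(0,\infty]$ be the radius of the largest ball about $x$ which embeds in it. If $\rho(x,\xi)<\infty$, this ball has ideal boundary points. We call them \emph{contact points}, and their planes the \emph{contact planes} at $(x,\xi)$. As $x$ ranges over a sheet, the contact points form a dense subset of its ideal points.

\begin{lemma}\label{radius}
The function $\rho$ is continuous. Let $P$ be a contact plane at $(x,\xi)$. For $(x',\xi')$ near $(x,\xi)$, the corresponding sheet has an ideal point with plane $P$, and
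\[
\rho(x',\xi')\leq 2/q_P(J_{x'},\xi'),
\]
with equality at $(x,\xi)$.
\end{lemma}

\begin{proof}
The equality is Lemma \ref{distance}. Let $a$ be the contact point, and choose $g$ near $1$ sending $(J_x,\xi)$ to $(J_{x'},\xi')$. Then $x'$ is the image under $T_g$ of a point close to $x$. By Corollary \ref{cones}, a straight segment joins $x'$ to the ideal point $T_ga$. This gives the inequality, and hence upper semicontinuity. Lower semicontinuity holds because embedded compact balls persist under small perturbations.
\end{proof}

\section{A sharp Lipschitz estimate}\label{sec3}

This section is devoted to the following statement.

\begin{prop}\label{key}
The planes of two joined ideal points meet.
\end{prop}

Let $B\colon F\to\R^2$ have singular values $s_1\geq s_2$, and let $\|B\|=s_1+s_2$ be its nuclear norm. In a suitable positive orthonormal basis of $\R^2$, the rows of $B$ are $s_1f_1$ and $s_2f_2$, with $f_1,f_2$ orthonormal. Such a change of basis multiplies $\pi(B)$ by a complex number of modulus $1$. With $\theta=if_1\cdot f_2\in[-1,1]$, we get
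\begin{equation}\label{norms}
|\pi(B)|^2=s_1^2+s_2^2-2s_1s_2\theta,\qquad
\|B\|^2=|\pi(B)|^2+2s_1s_2(1+\theta).
\end{equation}
Thus $\|B\|\geq|\pi(B)|$. We will obtain Proposition \ref{key} from an inequality in the opposite direction.

\begin{prop}\label{sharp}
Any two ideal points $a,b$ of a sheet satisfy $\|A(b)-A(a)\|\leq d(a,b)$.
\end{prop}

Say that a number $\kappa>0$ is \emph{admissible} if there is $K$ such that
\begin{equation}\label{admissible}
\|A(y)-A(x)\|\leq\kappa\,d(x,y)+K\bigl(r(x)+r(y)\bigr)
\end{equation}
for all points $x,y$ of all sheets. Large numbers are admissible by Lemma \ref{lipschitz}. We first show that it suffices to test straight segments.

\begin{lemma}\label{straight}
Suppose that \eqref{admissible} holds whenever $x$ and $y$ are the ends of a straight segment in a sheet. Then every $\kappa'>\kappa$ is admissible.
\end{lemma}

\begin{proof}
Fix $x,y\in S$ and a large number $\Lambda$. For $\eta>0$, join $x$ to $y$ by a minimizing geodesic $\gamma$ of the complete metric $(1+\eta/r)|dw|$. Its Euclidean curvature is at most $C\eta/r^2$. Comparing $\gamma$ with fixed paths of length close to $d(x,y)$, we see that, as $\eta\to0$,
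\[
\operatorname{length}(\gamma)=d(x,y)+o(1),\qquad \eta\int_\gamma\frac{|dw|}{r}=o(1).
\]
Cut $\gamma$ into consecutive blocks on which $\int|dw|/r=\Lambda$, and a shorter remainder. In each full block, mark a point where $r$ is minimal. The sum of the values of $r$ at the marked points is at most $\operatorname{length}(\gamma)/\Lambda$. These points cut $\gamma$ into arcs with $\int|dw|/r\leq2\Lambda$. On each arc, $r$ varies by a factor at most $e^{2C\Lambda}$.

Consider an arc on which $r$ has minimum $r_0$. Its length is at most $C_\Lambda r_0$, so it stays within distance $C'_\Lambda\eta$ of its chord. Choose $R>CC'_\Lambda$. If $r_0\geq R\eta$, the chord lifts to a segment of $S$ with the same ends, and we apply the hypothesis. The other arcs have total length at most $Re^{2C\Lambda}\eta\int_\gamma|dw|/r=o(1)$, and on them we use Lemma \ref{lipschitz}. Adding up and letting $\eta\to0$ gives \eqref{admissible} with $\kappa+2K/\Lambda$ in place of $\kappa$.
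\end{proof}

\begin{lemma}\label{ascent}
Fix $1<\kappa_1<\kappa_2$. There are $\mu,t_0>0$ with the following property. If $|\pi(B)|=1$ and $\kappa_1\leq\|B\|\leq\kappa_2$, then some one-parameter subgroup $(l_t)$ of $L$ with unit generator satisfies
\[
\frac{\|l_tB\|}{|\pi(l_tB)|}\geq(1+\mu t)\|B\|\qquad(0\leq t\leq t_0).
\]
\end{lemma}

\begin{proof}
By \eqref{norms}, $s_1s_2(1+\theta)$ is bounded away from $0$. We use two motions, neither of which decreases this quantity. The first fixes $f_1$ and rotates $f_2$ towards $if_1$. It decreases $|\pi(B)|^2$ at the rate $2s_1s_2\sqrt{1-\theta^2}$. The second replaces $(s_1,s_2)$ by $(e^{-t}s_1,e^ts_2)$. It decreases $|\pi(B)|^2$ at the rate $2(s_1^2-s_2^2)$.

If both rates vanished, we would have $\theta=1$ and $s_1=s_2$, hence $\pi(B)=0$. By compactness, the larger rate is bounded below. We conclude with the second formula in \eqref{norms}.
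\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $\kappa_*$ be the infimum of the admissible numbers. Since $r$ vanishes at ideal points, it is enough to show that $\kappa_*\leq1$. Suppose not, and fix $1<\kappa_1<\kappa_*$ and $\varepsilon>0$.

Let $[x,y]$ be a straight segment in a sheet. After applying some $a_r$, we may assume that it has length $1$. Let $A(s)$, $s\in[0,1]$, be the value of $A$ along it, and $B=A(1)-A(0)$. Then $|A'(s)|\leq C$, and $\pi(A'(s))=\pi(B)$ is a constant unit vector $v$.

Assume that $\|B\|\geq\kappa_1$, and take $l_t=\exp(tY)$ from Lemma \ref{ascent}. Transport the segment by $g=l_t^{-1}$. We obtain a path in another sheet, of length
\[
\int_0^1|\pi(l_tA'(s))|\,ds=\int_0^1\bigl(1+t\,v\cdot\pi(YA'(s))\bigr)ds+O(t^2)=|\pi(l_tB)|+O(t^2).
\]
By Lemma \ref{transport}, the values of $A$ at its ends differ by $l_tB+O(r(x)+r(y))$. Apply the admissibility of $\kappa_*+\varepsilon$ and divide by $|\pi(l_tB)|$. This gives
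\[
(1+\mu t)\|B\|\leq(\kappa_*+\varepsilon)(1+Ct^2)+K'\bigl(r(x)+r(y)\bigr).
\]
The constants do not depend on the segment, and only $K'$ depends on $\varepsilon$. Choose $t$, and then $\varepsilon$, so that
\[
\kappa_3:=(\kappa_*+\varepsilon)\frac{1+Ct^2}{1+\mu t}<\kappa_*.
\]
Then all straight segments satisfy \eqref{admissible} with $\kappa=\max(\kappa_1,\kappa_3)<\kappa_*$. This contradicts Lemma \ref{straight}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $a,b$ be joined, with planes $P,Q$. For $g$ near $1$, let $B_g$ be the difference of the $A$-coordinates of $g^{-1}Q$ and $g^{-1}P$. By Corollary \ref{cones}, the ideal points $T_ga$ and $T_gb$ are at distance $|\pi(B_g)|$. Proposition \ref{sharp} and \eqref{norms} give $s_2(1+\theta)=0$ for $B_g$.

Since $\dim F\geq3$, a small rotation of $F$ destroys the condition $\theta=-1$ and leaves $s_2$ unchanged. This is where we need $n\geq3$. It follows that $B_g$ has rank at most $1$ for all $g$ near $1$. The kernel of $B_g$ is isomorphic to $(g\Pi+P+Q)^\perp$, so
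\[
\dim(g\Pi+P+Q)=4+\operatorname{rank}B_g\leq5.
\]
By analyticity, $\dim(g\Pi+P+Q)\leq5$ for all $g\in G$.

Suppose that $P$ and $Q$ are transverse. Then $P+Q$ has signature $(2,2)$. Take orthonormal timelike vectors $e_1,e_2\in P+Q$ and orthonormal vectors $v_1,v_2\in(P+Q)^\perp$. The isotropic plane spanned by $e_1+v_1$ and $e_2+v_2$ is of the form $g\Pi$, and intersects $P+Q$ trivially. This is a contradiction.
\end{proof}

\section{Reduction of the holonomy: Proof of Proposition \ref{reduction}}\label{sec4}

We distinguish two cases, according to whether some sheet contains a pair of joined points.

\subsection{The case where two ideal points are joined}

\begin{prop}\label{caseone}
Suppose that some sheet contains joined points $a,b$. Then the holonomy preserves the line $\ell=P(a)\cap P(b)$.
\end{prop}

The two planes are distinct because $w(a)\neq w(b)$, so $\ell$ is indeed a line. Let $\mathfrak n_\ell=\ell\wedge\ell^\perp\subset\mathfrak g$. This Lie algebra is abelian, and $\exp\mathfrak n_\ell$ fixes every isotropic plane containing $\ell$. Its elements define vector fields on $\tM$. Let $\mathcal T$ be the set of points at which all these fields have complete integral curves.

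We need two properties of $\mathcal T$. First, for $x\in\mathcal T$ the whole orbit map $Y\mapsto\exp(Y)\cdot J_x$ lifts to $\tM$. So the flows preserve $\mathcal T$ and its interior. Second, let $\xi_1$ span $\ell$. Since $\pi$ maps the matrices with zero second row onto $F$, every line through $J_x$ in $\Sigma(J_x,\xi_1)$ is an integral curve of an element of $\mathfrak n_\ell$. Hence
\begin{equation}\label{infinite}
\rho(x,\xi_1)=\infty\qquad(x\in\mathcal T).
\end{equation}

\begin{lemma}\label{spindle}
The set $\mathcal T$ has nonempty interior.
\end{lemma}

\begin{proof}
For small $\alpha>0$, let $D_\alpha\subset F$ be the set of points from which $[a,b]$ is seen under an angle greater than $\pi-\alpha$. It is a strictly convex spindle with vertices $a$ and $b$. Fix $\alpha$ so that $D_\alpha$ lies in the convex set joining $a$ and $b$. Let $m$ be the midpoint of $[a,b]$.

We claim that $D_\alpha\subset\mathcal T$. This suffices: by Corollary \ref{cones}, the claim also applies to a thinner spindle between $T_ga$ and $T_gb$, and these spindles fill a neighbourhood of $m$ in $\tM$.

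Fix $Y\in\mathfrak n_\ell$ and let $g=\exp(sY)$. It fixes $P(a)$ and $P(b)$, so $\Phi_g$ fixes $a$ and $b$. For $|s|\leq s_0$, the set $T_g(D_\alpha)$ contains a copy of $D_{\alpha/2}$, in a sheet $S'$. Its vertices are ideal points with planes $P(a)$ and $P(b)$. We will show that this copy extends to a copy of $D_\alpha$. The latter depends continuously on $s$, so it is the image of $D_\alpha$ under the flow of $Y$. The number $s_0$ will depend only on $M$, $Y$, $\alpha$ and the two planes. The step can therefore be repeated, which proves the claim.

Fix a closed ball $K\subset D_{\alpha/2}$ about $m$. We start with an observation.

\smallskip
\noindent$(*)$ \emph{Let $z$ be an ideal boundary point of a convex subset of $S'$ containing $K$. If $z$ has its position in $D_\alpha$, then $w(gP(z))\notin D_\alpha$.}
\smallskip

Indeed, transport the cone spanned by $z$ and $K$ back by $g^{-1}$. For $s_0$ small, the point $T_{g^{-1}}T_gm$ lies in the original spindle, by continuity in $s$. By Corollary \ref{cones}, a straight segment joins it to an ideal point with position $w(gP(z))$. This position cannot lie in the original spindle, which is convex.

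Let $\beta\leq\alpha$ be the largest number such that $D_{\alpha/2}$ extends to a copy of $D_\beta$ in $S'$. Suppose that $\beta<\alpha$.

\begin{list}{\textbullet}{\setlength{\leftmargin}{1em}}
\item \emph{Assume that $D_\beta$ has an ideal boundary point $z\neq a,b$.} By strict convexity, $z$ is joined to $a$ and to $b$. So $P(z)$ meets both $P(a)$ and $P(b)$. If it did not contain $\ell$, these three planes would span an isotropic space of dimension $3$. Hence $P(z)\supset\ell$, and $w(gP(z))=w(z)\in D_\alpha$. This contradicts $(*)$.

\item \emph{Assume that it has none.} There are $\beta_k\downarrow\beta$ and $y_k\in D_{\beta_k}$ such that the segment $[m,y_k]$ does not lift to $S'$. By assumption, the points $y_k$ can accumulate only at the vertices, say $y_k\to a$.

Move a point $y$ from $m$ towards $y_k$, and stop when the convex hull of $y$, $K$ and $b$ first acquires an ideal point $z\neq b$. For large $k$, this hull is the union of the fixed cone spanned by $b$ and $K$ and the cone spanned by $y$ and $K$. So there is such a first time, and $\delta=|z-a|>0$ tends to $0$ as $k\to\infty$. The segment $(z,b)$ passes through the interior of $K$, so $z$ is joined to $b$. The cones spanned by $K$ and by $a$, respectively $z$, overlap within distance $O(\delta)$ of their vertices. Hence $d(a,z)=O(\delta)$.

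Choose the standard position so that $P(a)=\Pi'$. The pairing between $P(z)$ and $P(a)$ has matrix $-(\frac12AA^T+cj)$, where $(A,c)$ are the coordinates of $P(z)$. By Lemma \ref{lipschitz}(3), this matrix is $O(\delta^2)$. By Proposition \ref{key}, there is a unit vector $v\in P(z)\cap P(b)$. Its pairing with $P(a)$ is $O(\delta^2)$, and $P(b)\cap P(a)^\perp=\ell$. So $v$ is within $O(\delta^2)$ of $\ell$.

Thus $P(z)$ is within $O(\delta^2)$ of a plane fixed by $g$, and $w(gP(z))=w(z)+O(\delta^2)$. But $w(z)\in\overline{D_{\beta_k}}$ is at distance at least $\delta/C$ from the complement of $D_\alpha$. For large $k$, this contradicts $(*)$.
\end{list}
Therefore $\beta=\alpha$.
\end{proof}

To spread this property to the whole of $\tM$, we use the following consequence of Lemma \ref{distance}.

\begin{lemma}\label{chain}
If $\rho(x,\xi_1)=\infty$, then for every $\xi$, every contact plane at $(x,\xi)$ meets $\C\xi_1$.
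\end{lemma}

\begin{proof}
Let $P$ be a contact plane at $(x,\xi)$. Then $\xi\notin\C\xi_1$. Change the phase of $\xi_1$ so that $\langle\xi,\xi_1\rangle=0$. The vectors $\xi+t\xi_1$, $t\in\R$, are then isotropic. Set $\phi(t)=2/\rho(x,\xi+t\xi_1)$.

The function $\phi$ is continuous. By Lemma \ref{radius}, it is touched from below at each point by a convex function, namely $0$ or the restriction of a seminorm $q_Q(J_x,\cdot)$. So $\phi$ is convex. Moreover, $\phi(t)/|t|\to2/\rho(x,\xi_1)=0$ as $t\to\pm\infty$. Hence $\phi$ is constant.

It follows that the quadratic polynomial $q_P(J_x,\xi+t\xi_1)^2$ has a local maximum at $t=0$. Its leading coefficient $q_P(J_x,\xi_1)^2$ must vanish. We conclude by Lemma \ref{distance}.
\end{proof}

Let $\widehat M=\{(x,g)\in\tM\times G: g\cdot J_0=J_x\}$. This is a connected principal $H$-bundle over $\tM$, and its projection to $G$ is a local diffeomorphism. So left-invariant vector fields pull back to $\widehat M$. Those in $\mathfrak h$ are tangent to the fibres. The integral curves of those in $\mathfrak n=\operatorname{Lie}(N)$ project to straight lines in sheets. Since the real $H$-module $\mathfrak g/\mathfrak h\simeq\Lambda^2\C^{n,1}$ is irreducible, $\mathfrak h$ and $\mathfrak n$ generate $\mathfrak g$.

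\begin{proof}[Proof of Proposition \ref{caseone}]
Let $x$ be in the interior $\mathcal T^\circ$ of $\mathcal T$. We first show that every contact plane $P$ at $(x,\xi)$ contains $\ell$.

Let $x'$ be close to $x$ on the segment from $x$ to the contact point. Then $x'\in\mathcal T$, and $P$ is a contact plane at $(x',\xi)$. By \eqref{infinite} and Lemma \ref{chain}, $P$ meets $\ell+J_{x'}\ell$. Suppose that $\ell\not\subset P$. Then $P\cap\ell^\perp$ is a line, and $\ell+J_{x'}\ell$ is the fixed plane $Q=\ell+(P\cap\ell^\perp)$. The planes $Q$ and $\C\xi$ are complex lines for $J_x$, and only the first meets $P$. So they are transverse. Hence only one element of $\Sigma(J_x,\xi)$ preserves $Q$, whereas all the $J_{x'}$ do. This is a contradiction.

Next, let $g_s=\exp(sY)$ with $Y\in\mathfrak n_\ell$, and let $x_s\in\mathcal T^\circ$ be the integral curve of $Y$ through $x$. The contact planes at $(x_s,g_s\xi)$ contain $\ell$, so they are fixed by the flow. By Lemma \ref{radius}, the continuous function $s\mapsto\rho(x_s,g_s\xi)$ has a local maximum at every point. It is therefore constant. So the flow of $Y$ is defined for all time on the ball of radius $\rho(x,\xi)$ about $x$, and this ball lies in $\mathcal T$. Applying this to all pairs near $(x,\xi)$, we see that the ball lies in $\mathcal T^\circ$.

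As $\rho$ is continuous and positive, $\mathcal T^\circ$ is a union of sheets. Its preimage in $\widehat M$ is thus invariant under the local flows of $\mathfrak h$ and $\mathfrak n$. These flows connect any two points of $\widehat M$, by the Chow--Rashevskii theorem. Lemma \ref{spindle} now gives $\mathcal T^\circ=\tM$.

Hence all contact planes contain $\ell$. By density, so do the planes of all ideal points. These planes form a set which is invariant under the holonomy and contains $P(a)$ and $P(b)$. Their intersection is $\ell$, which is therefore invariant.
\end{proof}

\subsection{The case where no two ideal points are joined}

\begin{prop}\label{casetwo}
Suppose that no sheet contains joined points. Then every sheet has at most one ideal point.
\end{prop}

We keep this assumption until the end of the subsection. The idea is that each sheet looks like the complement of a convex set, and that transport bends any flat piece of its boundary the wrong way. The first lemma follows a classical proof of Motzkin's theorem on sets with unique nearest points.

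\begin{lemma}\label{halfspace}
Every ball embedded in a sheet is contained in an embedded half-space.
\end{lemma}

\begin{proof}
By passing to limits, it suffices to show that an embedded closed ball $B_0$ has its interior contained in arbitrarily large embedded balls. Otherwise, there is a largest such ball $B$, and it is larger than $B_0$. Its boundary contains at most one ideal point $a$, by assumption, and at most one point $y$ of $B_0$. Translate $B$ slightly, away from $a$ and towards $y$; if both points exist, use the direction $y-a$. The translated closed ball embeds and contains $B_0$ in its interior. So it can be enlarged, a contradiction.
\end{proof}

\begin{lemma}\label{bending}
Let $B\colon F\to\R^2$ be nonzero, and let $\nu\in F$. There is $Y\in\mathfrak g$ preserving $\Pi'$ such that the planes $P_\pm$ with coordinates $(\pm B,0)$ satisfy
\[
w(\exp(tY)P_\pm)=\pm\pi(B)+t\nu+O(t^2).
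\]
\end{lemma}

\begin{proof}
For $Z\colon\R^2\to F$, let $Y(u,f,\varphi)=(0,Zu,-Z^Tf)$. The $A$-coordinate of $\exp(tY)P_\pm$ is $\pm B+t\dot B+O(t^2)$, where
\[
\dot B=\tfrac12BB^TZ^T-BZB.
\]
We must check that $Z\mapsto\pi(\dot B)$ is onto. Use the basis of \eqref{norms}, and let $z_1,z_2$ be the columns of $Z$. Take $z_2=0$ and $s_2\,z_1\cdot f_2=0$. Then the second row of $\dot B$ vanishes, and the first is $\frac12s_1^2\bigl(z_1-2(z_1\cdot f_1)f_1\bigr)$. So the image contains $F$ if $s_2=0$, and contains $(if_2)^\perp$ in any case. If $s_2>0$, the choice $z_1=0$, $z_2=f_1$ gives $\pi(\dot B)=\frac12s_2^2f_1+s_1s_2\,if_2$, which is not orthogonal to $if_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{casetwo}]
Let $S$ be a sheet with at least two ideal points. Each $x\in S$ has a unique contact point $p(x)$. By Lemma \ref{halfspace}, the half-space $\mathcal H_x$ tangent at $p(x)$ to the maximal ball about $x$ is embedded.

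For $x'$ near $x$, the half-spaces $\mathcal H_x$ and $\mathcal H_{x'}$ intersect. By \eqref{overlap}, the positions satisfy
\[
(x-p(x))\cdot(p(x')-p(x))\leq0,\qquad (x'-p(x'))\cdot(p(x)-p(x'))\leq0.
\]
Adding, we get $|p(x)-p(x')|\leq|x-x'|$. So the inward unit normal $\nu_x$ of $\mathcal H_x$ is continuous in $x$. Passing through $\mathcal H_x\cap\mathcal H_{x'}$, we also get $d(p(x),p(x'))\leq C|p(x)-p(x')|$.

The map $p$ is not constant, since contact points are dense among ideal points. Its restriction to some short segment is thus a Lipschitz curve $a(s)$ of ideal points, with nonconstant position. Let $(A(s),c(s))$ be the coordinates of their planes. By Lemma \ref{lipschitz}(3), applied at each point, this curve is horizontal in $N$: $c'=\omega(A,A')$ almost everywhere. We may assume that $s=0$ is a Lebesgue point of $A'$, that $B=A'(0)$ satisfies $|\pi(B)|=1$, and that $P(a(0))=\Pi'$. Then $c(s)=o(s^2)$.

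Let $\delta>0$, and change the standard position by $a_\delta^{-1}$. Put $b_0=a(0)$ and $b_\pm=a(\pm\delta)$. As $\delta\to0$, the coordinates of $P(b_\pm)$ tend to $(\pm B,0)$, and the normals at $b_\pm$ tend to the normal $\nu$ at $b_0$.

Take $Y$ from Lemma \ref{bending}. Transport the three half-balls of radius $20$ at $b_0,b_\pm$ by $g=\exp(-tY)$, where $t>0$ is small and independent of $\delta$. By Corollary \ref{cones}, we obtain three cones of length $10$, half-angle $\pi/3$ and axis direction $\nu$. They lie in a single sheet and have a common point. Their vertices are ideal points $b'_0,b'_\pm$, with positions
\[
b_0'=0,\qquad b'_++b'_-=2t\nu+O(t^2)+o(1).
\]
The first cone contains the ball with centre $\delta\nu$ and radius $\delta\sqrt3/2$. By Lemma \ref{halfspace}, this ball lies in an embedded half-space $\mathcal H$. Since $\mathcal H$ does not contain $b_0'$, its inward unit normal $\nu'$ satisfies $\nu'\cdot\nu\geq\sqrt3/2$. Hence $\mathcal H$ contains the point $5\nu$ of the first cone, and so meets all three cones. By \eqref{overlap}, $\nu'\cdot b'_\pm\leq\delta$. Adding these two inequalities and letting $\delta\to0$ gives $\sqrt3\,t\leq O(t^2)$. This is false for small $t$.
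\end{proof}

We can now conclude this section.

\begin{proof}[Proof of Proposition \ref{reduction}]
If some sheet contains joined points, Proposition \ref{caseone} gives (1). Otherwise, each sheet has at most one ideal point. By Lemma \ref{radius}, the contact plane is then a locally constant function on $\{\rho<\infty\}$.

Let $P$ be one of its values. Let $\mathcal W$ be the set of pairs $(x,\xi)$ such that $\C\xi$ is transverse to $P$. It is open and dense. It is also connected, since for each $x$ we remove a circle or a point from the sphere $S^{2n-1}$ of isotropic complex lines.

The subset of $\mathcal W$ where $P$ is the contact plane is open. On it, $\rho$ is the distance from $J_x$ to the element of the slice preserving $P$, and this distance is finite and continuous on $\mathcal W$. So $\rho<\infty$ on the closure of this subset in $\mathcal W$, and the subset is closed. Thus $P$ is the contact plane on all of $\mathcal W$.

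By density, $P$ is the only contact plane, so the holonomy preserves it. It is a contact plane at every $x$, so no $J_x$ preserves it. This gives (2).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec5}

The last ingredient is the proportionality principle of Hirzebruch and Kobayashi--Ono \cite{KO}. Its proof is local, so it does not require completeness.

\begin{lemma}\label{euler}
The Euler characteristic of $M$ is nonzero.
\end{lemma}

\begin{proof}
The canonical connection of $\X$ has structure group $H$ and descends to $M$. Its Euler form is $G$-invariant, hence a constant multiple of the volume form. The constant is computed from the bracket on $\mathfrak g/\mathfrak h$, and whether it vanishes depends only on the complexified symmetric pair. The compact dual $\SO(2n+2)/\U(n+1)$ has the same complexification, and its Euler characteristic is $2^n$. So the constant is nonzero.
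\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that some sheet has an ideal point. We apply Proposition \ref{reduction} and define an equivariant family of planes $V_x\subset\R^{2n,2}$ with $J_xV_x\neq V_x$.
\begin{itemize}
\item If the holonomy preserves an isotropic line $\ell$, let $V_x=\ell\oplus\sigma_x\ell$. This plane has signature $(1,1)$, so it is not a complex line.
\item In the second case, let $V_x$ be the invariant isotropic plane.
\end{itemize}
Identify $\mathfrak g$ with $\Lambda^2\R^{2n,2}$. A generator $Y$ of $\Lambda^2V_x$ has image $V_x$, so it does not commute with $J_x$. Hence $[Y,J_x]$ is a nonzero tangent vector to $\X$ at $J_x$. These vectors span a line field on $M$, contradicting Lemma \ref{euler}.

So all sheets are complete, and the vector fields of $\mathfrak n$ on $\widehat M$ are complete. Those of $\mathfrak h$ are complete as well, and together they generate $\mathfrak g$. By a theorem of Palais \cite[Chapter IV]{Pa}, a finite-dimensional Lie algebra of vector fields generated by complete fields integrates to an action of the corresponding simply connected group. The local diffeomorphism $\widehat M\to G$ is equivariant for this action, so it is a covering. Therefore $\dev\colon\tM\to\X$ is a covering. As $\X$ is simply connected, $\dev$ is a diffeomorphism. Finally, symmetric spaces are geodesically complete, and hence so is $M$.
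\end{proof}

\end{document}
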